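\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ceff}{c_{\mathrm{eff}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[The Cardy bound and $W$-algebras]{Unitary vertex algebras, the Cardy bound and principal $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every strongly finitely generated unitary vertex operator algebra $V$ of central charge $c$ obeys the Cardy bound $\dim V_N=O(e^{2\pi\sqrt{cN/6}})$. Neither rationality nor modular invariance is assumed. The proof shows that $V$ is strongly local, so that it generates a conformal net, and that the $S$-transform of its trace function is positive. We deduce that every unitary $C_2$-cofinite vertex operator algebra is rational. We also extend the Friedan--Qiu--Shenker list of central charges to principal $W$-algebras: we find all real non-critical levels at which $\W_k(\g)$ is unitary, and all complex ones when $\g$ is simply laced.
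\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal L_c$ be the simple Virasoro vertex algebra of central charge $c$. By theorems of Friedan, Qiu and Shenker and of Goddard, Kent and Olive \cite{FQS,GKO},
$$\mathcal L_c\text{ is unitary}\ \Leftrightarrow\ c\geq 1\ \text{ or }\ c=1-\frac{6}{m(m+1)},\quad m=2,3,\dots.$$
This is the case $\g=\mathfrak{sl}_2$ of the unitarity problem for the simple principal $W$-algebras $\W_k(\g)$. For simply laced $\g$, a discrete series of unitary examples was established in \cite{ACL}. Mizoguchi studied non-unitarity in type $A$ by means of determinants \cite{Miz}, and Carpi, Tanimoto and Weiner proved that the $W_3$-algebra is unitary for $c\geq2$ \cite{CTW2}. For recent work that includes other nilpotent elements see \cite{KMP}.

Permutation orbifolds show that the general answer cannot be read off from the minimal series. Milas, Penn and Sadowski \cite[Section 5]{MPS} identified the $S_2$-orbifolds of $\mathcal L_c^{\otimes2}$, for an infinite set of unitary values $c<1$, with algebras $\W_k(\mathfrak{sp}_{2n})$ at non-admissible levels. The original aim of this paper was to find all unitary principal $W$-algebras, these included.

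We do this by a general inequality. Let $V$ be any strongly finitely generated unitary vertex operator algebra of central charge $c$. We prove that
\begin{equation}\label{main}
\frac{\tr_V L_0e^{-\beta L_0}}{\tr_V e^{-\beta L_0}}\ \leq\ \frac{c}{24}\Big(1+\frac{4\pi^2}{\beta^2}\Big)\qquad\text{for all }\beta>0 .
\end{equation}
Hence $V$ grows no faster than Cardy's formula \cite{Ca} allows. For rational theories such growth estimates come from modular invariance. Here $V$ may have a continuum of modules, and no module other than $V$ itself is assumed to be unitary.

The proof passes through operator algebras. Carpi, Kawahigashi, Longo and Weiner \cite{CKLW} attached a conformal net to each \emph{strongly local} unitary vertex operator algebra, and conjectured that strong locality always holds. It was known for many families \cite{CKLW}, for the $W_3$-algebra \cite{CTW1} and, by a recent preprint, for strongly rational algebras \cite{OAI}. We prove it for all strongly finitely generated ones.

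Section 2 fixes notation. In Section 3 we prove an energy bound with the scale invariant exponent, and in Section 4 we deduce strong locality (Theorem \ref{local}). In Section 5 we use the tensor square of the net to show that the $S$-transformed trace function is positive, and obtain our main result \eqref{main} (Theorem \ref{cardy}). In Section 6 the same positivity, together with McRae's work \cite{Mc}, shows that unitary lisse vertex operator algebras are rational (Theorem \ref{rational}). Section 7 contains the classification of unitary principal $W$-algebras (Theorem \ref{class}). The orbifolds of \cite{MPS} appear there as one line in a two-parameter family. Section 8 lists what remains open.

\section{Unitary vertex algebras}

All vertex operator algebras are of CFT type: $V=\bigoplus_{N\geq0}V_N$ and $V_0=\CC\vac$. For $a\in V_d$ we write
$$Y(a,z)=\sum_{j}a_{(j)}z^{-j-1}=\sum_m a_mz^{-m-d},$$
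and we extend $a\mapsto a_m$ linearly. Thus $a_m$ lowers weights by $m$. \emph{Lisse} means $C_2$-cofinite.

If $L_1V_1=0$, then $V$ has a unique invariant bilinear form with $(\vac,\vac)=1$. We call such a $V$ \emph{unitary} if it has an antilinear involutive automorphism $\Theta$, fixing the conformal vector $\omega$, for which $\langle u,v\rangle=(\Theta u,v)$ is positive definite \cite{CKLW,DL}. Then $V$ is simple and self-contragredient, and $c\geq0$. We denote its Hilbert space completion by $\HH$. A quasi-primary vector $a$ is \emph{Hermitian} if $a_m^*=a_{-m}$. Such vectors span a complement of $L_{-1}V$, so strong generators can be chosen among them.

\emph{In Sections 3--6, $V$ is unitary and strongly finitely generated.} In particular $\dim V_N\leq e^{C\sqrt N}$, and $e^{-\beta L_0}$ is of trace class for $\beta>0$.

\subsection{Characters}
The growth of $V$ is measured by
$$\ceff(V)=\limsup_{\beta\to0^+}\frac{6\beta}{\pi^2}\log\tr_Ve^{-\beta L_0}.$$
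If $V$ is freely generated by $r$ fields, then $\ceff(V)=r$.

We recall some formulas of Zhu \cite{Zh}, normalized as in \cite{DLM2}. The fields $Y[a,z]=Y(e^{zL_0}a,e^z-1)=\sum_j a[j]z^{-j-1}$ define a second vertex operator algebra structure on $V$, with conformal vector $\tilde\omega=\omega-\frac c{24}\vac$ and grading operator $L[0]$. Put $q=e^{2\pi i\tau}$ and, for a module $X$,
$$Z_X(v,\tau)=\tr_X v_0\,q^{L_0-c/24}.$$
For $j\geq2$ and $0<\operatorname{Re}z<2\pi\operatorname{Im}\tau$ let
$$\wp_j(z,\tau)=\frac1{(j-1)!}\sum_{m\neq0}\frac{m^{j-1}e^{-mz}}{1-q^m}.$$
This extends to an elliptic function for the lattice $2\pi i(\ZZ+\ZZ\tau)$, with poles only on the lattice. Define $E_j(\tau)$ by $\wp_j=z^{-j}+E_j+O(z)$. Since $\wp_j-E_j$ is determined by the lattice,
\begin{equation}\label{wpS}
\wp_j(z,-1/\tau)-E_j(-1/\tau)=(-\tau)^j\big(\wp_j(-\tau z,\tau)-E_j(\tau)\big).
\end{equation}
Set $a\circ_\tau b=a[-1]b-\sum_{j\geq1}E_{j+1}(\tau)\,a[j]b$. Zhu's recursion, which uses only the Jacobi identity and cyclicity of the trace, reads
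\begin{align}
\tr_Xa_0b_0\,q^{L_0-c/24}&=Z_X(a\circ_\tau b,\tau),\label{zhu0}\\
\sum_{m\in\ZZ}e^{-mz}\tr_Xa_mb_{-m}\,q^{L_0-c/24}&=Z_X(a\circ_\tau b,\tau)+\sum_{j\geq1}\wp_{j+1}(z,\tau)Z_X(a[j]b,\tau).\label{zhu1}
\end{align}
Let $a*b=\sum_i\binom{\wt a}{i}a_{(i-1)}b$ be the product that defines the Zhu algebra $A(V)$. The constant term of the $q$-expansion of $a\circ_\tau b$ has class $\frac12([a][b]+[b][a])$ in $A(V)$.

For unitary $V$ we put
$$v^\dagger=(-1)^{L[0]}\Theta v=e^{L_1}(-1)^{L_0}\Theta v.$$
This induces an antilinear anti-automorphism of $A(V)$ which fixes $[\omega]$. Finally, the $S$-transform is
$$SZ_X(v,\tau)=Z_X\big((-\tau)^{-L[0]}v,-1/\tau\big).$$

\section{Energy bounds}

Let $\Pi_N$ be the projection onto the weights less than $N$, and write $\|X\|_N=\|\Pi_NX\Pi_N\|$. Let $\phi(u)=\sum_mu_m$ be the field of $u$ at the point $1$. Only the modes with $|m|<N$ contribute to $\|\phi(u)\|_N$. For a smooth function $f=\sum \hat f_me^{im\theta}$ on the circle put $Y(u,f)=\sum\hat f_mu_m$. This is the integral of $f$ against the rotates of $\phi(u)$, so
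\begin{equation}\label{L1}
\|Y(u,f)\|_N\leq\|f\|_{L^1}\|\phi(u)\|_N,
\end{equation}
where $L^p$-norms refer to $d\theta/2\pi$.

\begin{prop}\label{energy}
For each $u\in V_{\leq d}$ there is a constant $C$ such that $\|\phi(u)\|_N\leq CN^d$ for all $N\geq1$.
\end{prop}

\begin{proof}
Fix a finite set of Hermitian quasi-primary strong generators of positive weight, and fix $N$. Let $\Lambda\geq1$ be the least number such that
\begin{equation}\label{Lambda}
\Big\|\sum_{m\in I}a_m\Big\|_N\leq(\Lambda N)^{\wt a}
\end{equation}
for every generator $a$ and every interval $I\subset\ZZ$. Below, the constants $C$ do not depend on $N$ or $\Lambda$.

\emph{Step 1.} We claim that
\begin{equation}\label{step1}
\|\phi(u)\|_N\leq C_u(\Lambda N)^d\qquad(u\in V_{\leq d}).
\end{equation}
Let $D=L_{-1}+L_0$, so that $(Da)_m=-ma_m$. The top component of $(D^ja)*v$ is $j!\,a_{(-j-1)}v$. Hence $V_{\leq d}$ is spanned by $\vac$ and the vectors $(D^ja)*v$ with $a$ a generator and $j+\wt a+\wt v\leq d$. The Jacobi identity gives
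$$\phi\big((D^ja)*v\big)=\Big(\sum_{m\leq0}(-m)^ja_m\Big)\phi(v)+\phi(v)\Big(\sum_{m>0}(-m)^ja_m\Big).$$
After compressing by $\Pi_N$ we may insert $\Pi_N$ between the factors, because the first sum does not lower weights and the second does not raise them. By \eqref{Lambda} and summation by parts, each sum has norm at most $N^j(\Lambda N)^{\wt a}$. Now \eqref{step1} follows by induction on $d$.

\emph{Step 2.} Let $a$ be a generator of weight $d$. By skew-symmetry, $a_{(0)}a$ is a linear combination of the vectors $L_{-1}^j(a_{(j)}a)$ with $j\geq1$. So the commutator formula takes the form
$$[a_m,a_{-m'}]=\sum_{j=1}^{2d-1}p_j(m,m')\,(a_{(j)}a)_{m-m'}$$
with fixed polynomials $p_j$ of degree at most $j$. Let $1\leq K\leq N$, let $I\subset[K,2K)$ be an interval, and put $B=\sum_{m\in I}a_m$. A monomial $m^sm'^t$ of $p_j$ contributes $Y(a_{(j)}a,f_s\bar f_t)$ to $[B,B^*]$, where $f_s=\sum_{m\in I}m^se^{im\theta}$. We have $\|f_s\bar f_t\|_{L^1}\leq\|f_s\|_{L^2}\|f_t\|_{L^2}\leq|I|(2K)^j$. So \eqref{L1} and \eqref{step1} give
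\begin{equation}\label{comm}
\|[B,B^*]\|_N\leq C|I|\sum_{j=1}^{2d-1}K^j(\Lambda N)^{2d-1-j}\leq C|I|K(\Lambda N)^{2d-2}.
\end{equation}
We now use an argument of Buchholz \cite{Bu}. Since $B$ lowers weights by at least $K$, we have $B\Pi_n=\Pi_{n-K}B\Pi_n$. Thus for $n\leq N$
$$\|B\Pi_n\|^2\leq\|B^*\Pi_{n-K}\|^2\leq\|B\Pi_{n-K}\|^2+\|[B,B^*]\|_N,$$
and $B\Pi_n=0$ for $n\leq K$. Iterating at most $N/K$ times yields $\|B\|_N\leq C\sqrt{KN}\,(\Lambda N)^{d-1}$. Sum this over $K=1,2,4,\dots$ up to $N$, and take adjoints for the negative modes. For every interval $I\subset\ZZ$ we get
\begin{equation}\label{step2}
\Big\|\sum_{m\in I,\ m\neq0}a_m\Big\|_N\leq CN(\Lambda N)^{d-1}.
\end{equation}

\emph{Step 3.} For the zero mode we use
$$[L_N,a_{-N}]=Nd\,a_0+\sum_{j=1}^d\binom{N+1}{j+1}(L_ja)_0 .$$
Both $a_N\Pi_N$ and $L_N\Pi_N$ vanish. Hence $\|a_{-N}\Pi_N\|^2\leq CN(\Lambda N)^{2d-2}$ by \eqref{comm} with $I=\{N\}$, and $\|L_{-N}\Pi_N\|^2\leq CN^3$ by the Virasoro relations. The compression of the left-hand side is $(L_{-N}\Pi_N)^*a_{-N}\Pi_N$, so its norm is at most $CN^2(\Lambda N)^{d-1}$. By \eqref{L1} and \eqref{step1}, each term of the sum obeys the same bound. Therefore $\|a_0\|_N\leq CN(\Lambda N)^{d-1}$.

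If $\Lambda>1$, then equality holds in \eqref{Lambda} for some $a$ and $I$. Steps 2 and 3 give $(\Lambda N)^d\leq CN(\Lambda N)^{d-1}$, that is, $\Lambda\leq C$. Now \eqref{step1} is the assertion.
\end{proof}

In particular $\|u_mv\|\leq C(1+|m|)^d\|(1+L_0)^dv\|$, so $V$ is energy-bounded in the sense of \cite{CKLW}.

\section{The conformal net $\mathcal A_V$}

We use the following facts about energy-bounded unitary vertex operator algebras \cite[Sections 3, 6, 8]{CKLW}, \cite{TL}. Let $\HH^\infty$ be the Fr\'echet space of smooth vectors of $L_0$.

\begin{itemize}
\item[(i)] The operators $Y(u,f)$ are closable and act continuously on $\HH^\infty$, where they depend continuously on $f$. They commute on $\HH^\infty$ when the test functions have disjoint supports.
\item[(ii)] The Virasoro algebra integrates to a projective unitary representation $U$ of $\operatorname{Diff}_+(S^1)$ preserving $\HH^\infty$. For real $\chi$, the operator $T(\chi)=Y(\omega,\chi)$ is essentially self-adjoint. The group $e^{itT(\chi)}$ implements the flow of $\chi\partial_\theta$ and acts continuously on $\HH^\infty$.
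\item[(iii)] If $a$ is primary of weight $d$, then $U(\gamma)Y(a,f)U(\gamma)^*=Y(a,(\gamma'^{\,d-1}f)\circ\gamma^{-1})$. If $\chi$ and $f$ are supported in disjoint intervals, then $e^{itT(\chi)}$ commutes with $Y(a,f)$ and with $Y(\omega,f)$.
\end{itemize}

Let $W^*(X)$ be the von Neumann algebra generated by the closure $\overline X$ of $X$. For an open interval $I\subset S^1$, let $\mathcal A_V(I)$ be generated by all $W^*(Y(u,f))$ with $f\in C_c^\infty(I)$. One calls $V$ \emph{strongly local} if the algebras of disjoint intervals commute. In that case $\mathcal A_V$ is a conformal net. By \cite[Theorem 8.1]{CKLW}, it suffices to check commutativity for a set of quasi-primary generators of $V$.

The idea of controlling a field by a localized energy operator, and of obtaining such control from diffeomorphism covariance, is due to Carpi, Tanimoto and Weiner \cite{CTW1}. Their hypothesis is a bound of order $d-1$ on the modes. We use Proposition \ref{energy} in its place.

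\begin{lem}\label{localbound}
Let $a$ be primary of weight $d$ and let $f\in C_c^\infty(I)$. There are a real function $\chi\in C_c^\infty(I)$ and real constants $b,C$ such that $A=T(\chi)+b$ satisfies
$$\|Y(a,f)\psi\|\leq C\|A^{2d+2}\psi\|\qquad(\psi\in\HH^\infty).$$
\end{lem}

\begin{proof}
Put $k=d+1$. For $R\geq1$ let $G=1+L_0/R$. Decompose $\HH$ into the spectral subspaces $2^i\leq G<2^{i+1}$. By \eqref{L1} and Proposition \ref{energy}, for every smooth $g$,
$$\|G^{-k}Y(a,g)G^{-k}\|\leq C\|g\|_{L^1}\sum_{i,j\geq0}2^{-k(i+j)}\big(2^{\max(i,j)}R\big)^d\leq CR^d\|g\|_{L^1}.$$
Since $[L_0,Y(a,g)]=Y(a,ig')$, we have $G^kY(a,g)=\sum_j\binom kj(i/R)^jY(a,g^{(j)})G^{k-j}$. Applying $G^{-k}$ gives, with $C$ independent of $R$,
\begin{equation}\label{scaled}
\|Y(a,g)\psi\|\leq C\sum_{j=0}^kR^{d-j}\|g^{(j)}\|_{L^1}\,\|G^{2k}\psi\| .
\end{equation}

Choose $\chi=\chi_0^2$, where $\chi_0\in C_c^\infty(I)$ takes values in $[0,1]$ and equals $1$ near the support of $f$. For $0<\epsilon<1$ let $\chi_\epsilon=(1-\epsilon)\chi+\epsilon$ and $R=\|1/\chi_\epsilon\|_{L^1}\geq1$. Let $\gamma$ be a diffeomorphism with $\gamma'=1/(R\chi_\epsilon)$. It carries $\chi_\epsilon\partial_\theta$ to $R^{-1}\partial_\theta$. The transformation law of the Virasoro field (cf.\ \cite{FH}) gives
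$$U(\gamma)T(\chi_\epsilon)U(\gamma)^*=\frac{L_0}R+b_\epsilon,\qquad
b_\epsilon=\frac c{24}\left(\int_0^{2\pi}\Big(\chi_\epsilon-\frac{\chi_\epsilon'^{\,2}}{\chi_\epsilon}\Big)\frac{d\theta}{2\pi}-\frac1R\right).$$
The numbers $b_\epsilon$ are bounded, because $\chi_\epsilon'^{\,2}/\chi_\epsilon\leq4\chi_0'^{\,2}$. Near the support of $f$ we have $\gamma'=1/R$. So $g=(\gamma'^{\,d-1}f)\circ\gamma^{-1}$ satisfies $R^{d-j}\|g^{(j)}\|_{L^1}=\|f^{(j)}\|_{L^1}$. By (iii) and \eqref{scaled},
$$\|Y(a,f)\psi\|\leq C\|(T(\chi_\epsilon)+1-b_\epsilon)^{2k}\psi\|$$
with $C$ independent of $\epsilon$. Let $\epsilon\to0$ along a sequence on which $b_\epsilon$ converges.
\end{proof}

\begin{thm}\label{local}
Every strongly finitely generated unitary vertex operator algebra is strongly local.
\end{thm}

\begin{proof}
As a Virasoro module $V$ is completely reducible, so it is generated by $\omega$ and the Hermitian primary vectors. Let $X=Y(a,f)$ and $X'=Y(a',f')$ be fields of two such generators, smeared in disjoint intervals. We must show that $W^*(X)$ and $W^*(X')$ commute. For $a=\omega$ this follows from (iii). So let $a$ be primary, and take $A$ from Lemma \ref{localbound}. By (iii), bounded functions of $\overline A$ commute with $W^*(X')$.

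Choose a function $\varphi$ with $\varphi(0)=1$ whose Fourier transform lies in $C_c^\infty(\RR)$, and put $\varphi_n=\varphi(\overline A/n)$. By (ii) and (iii), $\varphi_n$ and $\varphi_n^*$ preserve $\HH^\infty$ and commute there with $X'$. By (i), the same holds for $x_n=X\varphi_n$ and for its formal adjoint $\varphi_n^*Y(a,\bar f)$. Since $\varphi$ decays rapidly, $x_n$ is bounded by the lemma. Hence $x_n$ and $x_n^*$ commute with $\overline{X'}$, and so with $W^*(X')$. Also $\overline X\varphi_n=x_n$ on all of $\HH$.

Let $y\in W^*(X')$ and $\psi\in\HH^\infty$. Then $\varphi_ny\psi\to y\psi$, and
$$\overline X\varphi_ny\psi=x_ny\psi=yX\varphi_n\psi\longrightarrow yX\psi,$$
where the limit follows from the lemma because $A^{2d+2}(\varphi_n-1)\psi\to0$. Thus $y\overline X\subset\overline Xy$ for all $y\in W^*(X')$, as required.
\end{proof}

\section{The tensor square and the Cardy bound}

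Let $I$ be the half circle $0<\theta<\pi$ and let $M=\mathcal A_V(I)$. By Theorem \ref{local}, the vacuum is cyclic and separating for $M$. Let $\Delta$ and $J$ be its modular operator and modular conjugation. Then $J$ extends $\Theta$ \cite[Section 8 and Appendix B]{CKLW}.

For $x\in M$ write $\widehat x=\Delta^{1/4}x\vac$. The \emph{natural cone} is the closure of $\{\widehat x: x\geq0\}$. For any von Neumann algebra with a cyclic and separating vector, this cone is self-dual and is preserved by the operators $xJxJ$ \cite[Section 2.5.4]{BR}.

The next statement is a form of reflection positivity for traces. Analogues are familiar for lattice systems \cite{FILS} and, in physics, for the twist fields of permutation orbifolds \cite{CH}. The link between $e^{-\beta L_0}$ and inclusions of local algebras goes back to \cite{BDL}.

\begin{prop}\label{RP}
For $x\in M$ and $\beta>0$ we have $\tr_{\HH}\big(xJxJ\,e^{-\beta L_0}\big)\geq0$.
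\end{prop}

\begin{proof}
Let $\mathcal P_n\subset\HH^{n\times n}$ be the closure of the set of matrices $(\widehat{x_{ij}})$ with $(x_{ij})\in M\otimes M_n(\CC)$ positive. This is the natural cone of $M\otimes M_n(\CC)$. We first show that $e^{-tL_0}$, applied entrywise, preserves $\mathcal P_n$.

Let $H$ be one of the positive operators $H_\pm=\overline{T(1\pm\cos\theta)}$. Its flow fixes exactly one endpoint of $I$. So there is a sign $\varepsilon$ such that $U(s)=e^{i\varepsilon sH}$ satisfies $U(s)MU(s)^*\subset M$ for $s\geq0$. By Borchers' theorem \cite{Bo},
$$\Delta^{it}U(s)x\vac=U(e^{-2\pi\varepsilon t}s)\Delta^{it}x\vac\qquad(x\in M,\ s\geq 0).$$
Both sides continue analytically to $-\frac12<\operatorname{Im}t<0$. At $t=-i/4$ we find that $e^{-sH}\widehat x=\widehat{\alpha(x)}$, where $\alpha=\operatorname{Ad}U(s)$ is a $*$-endomorphism of $M$. Hence $e^{-sH_\pm}$ preserves $\mathcal P_n$. Since $H_++H_-=2L_0$, the Trotter product formula proves the claim.

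Now identify $\HH\otimes\overline\HH$ with the Hilbert--Schmidt operators on $\HH$. Let $\mathcal P$ be the natural cone of $M\,\overline\otimes\,\overline M$ for the vector $\vac\otimes\overline\vac$, and consider the vector $\xi=e^{-\beta L_0/2}$. For $X=\sum_{i=1}^nx_i\otimes\overline{y_i}$ we have
$$\big\langle\widehat{X^*X},\xi\big\rangle=\sum_{i,j}\big\langle\widehat{x_i^*x_j},\,e^{-\beta L_0/2}\,\widehat{y_i^*y_j}\big\rangle\geq0,$$
since the sum is the inner product of two elements of $\mathcal P_n$. By Kaplansky's density theorem the vectors $\widehat{X^*X}$ are dense in $\mathcal P$. So $\xi\in\mathcal P$ by self-duality. Then also $(xJxJ\otimes1)\xi\in\mathcal P$, and its inner product with $\xi$ is the trace in question.
\end{proof}

\begin{prop}\label{positive}
For $v\in V$, $\tau\in i\RR_{>0}$ and every integer $m\geq1$,
$$SZ_V(v\circ_\tau v^\dagger,\tau)\geq0\qquad\text{and}\qquad\sum_{j\geq1}\frac{m^j}{j!}\,SZ_V(v[j]v^\dagger,\tau)\geq0 .$$
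\end{prop}

\begin{proof}
All traces converge by Proposition \ref{energy}. Write $\tau=2\pi i/\beta$ and $a=(-\tau)^{-L[0]}v$. Since $\tau$ is imaginary, $\Theta a=(-\tau)^{-L[0]}v^\dagger$. By \eqref{zhu1} at $-1/\tau$, the function
$$F(z)=\sum_me^{-mz}\tr_Va_m(\Theta a)_{-m}\,e^{-\beta(L_0-c/24)}\qquad(0<\operatorname{Re}z<\beta)$$
continues holomorphically across the segment $i(0,2\pi)$.

Let $f\in C_c^\infty(I)$ and $X=\overline{Y(a,f)}$. The operators $x_n=X1_{[0,n]}(|X|)$ lie in $M$. For $\psi\in V$ we have $x_n\psi\to X\psi$ and $x_n^*\psi\to X^*\psi$, with norms bounded by those of the limits. By the energy bounds and dominated convergence, Proposition \ref{RP} holds with $X$ in place of $x$. This says that
$$\int_0^\pi\!\!\int_0^\pi f(\theta)\overline{f(\theta')}\,F\big(i(\theta+\theta')\big)\,d\theta\,d\theta'\geq0 .$$
By the Bernstein--Widder theorem \cite[Chapter VI, \S21]{Wi}, the function $u\mapsto F(iu)$ on $(0,2\pi)$ is then the two-sided Laplace transform of a positive measure.

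On the other hand $a[j]\Theta a=(-\tau)^{-j-1}(-\tau)^{-L[0]}(v[j]v^\dagger)$. So \eqref{zhu1} and \eqref{wpS} give the absolutely convergent expansion
$$F(iu)=SZ_V(v\circ_\tau v^\dagger,\tau)+\sum_{m\neq0}\frac{e^{-2\pi mu/\beta}}{1-q^m}\sum_{j\geq1}\frac{m^j}{j!}SZ_V(v[j]v^\dagger,\tau)$$
for $0<u<2\pi$. By uniqueness of Laplace transforms, all its coefficients are non-negative.
\end{proof}

\begin{thm}\label{cardy}
Every strongly finitely generated unitary vertex operator algebra $V$ satisfies \eqref{main}. Consequently
$$\ceff(V)\leq c\qquad\text{and}\qquad\dim V_N=O\big(e^{2\pi\sqrt{cN/6}}\big).$$
\end{thm}

\begin{proof}
Take $v=\tilde\omega$ and $m=1$ in Proposition \ref{positive}. We have $v^\dagger=v$, $v[1]v=2\tilde\omega$ and $v[3]v=\frac c2\vac$, and the other terms vanish. Thus
$$2\,SZ_V(\tilde\omega,\tau)+\frac c{12}\,SZ_V(\vac,\tau)\geq0 .$$
Put $\tau=2\pi i/\beta$ and $Z(\beta)=\tr_Ve^{-\beta(L_0-c/24)}$. Then $SZ_V(\vac,\tau)=Z(\beta)$ and $SZ_V(\tilde\omega,\tau)=\frac{\beta^2}{4\pi^2}Z'(\beta)$. Hence $-Z'/Z\leq\pi^2c/6\beta^2$, which is \eqref{main}.

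It follows that $Z(\beta)e^{-\pi^2c/6\beta}$ is non-decreasing, and so is bounded on $(0,1]$. This gives $\ceff\leq c$ and $\dim V_N\leq Ce^{\beta N+\pi^2c/6\beta}$ for $\beta\leq1$. If $c>0$, take $\beta=\pi\sqrt{c/6N}$. If $c=0$, then $V=\CC$.
\end{proof}

\begin{cor}
A unitary vertex operator algebra that is freely generated by $r$ fields has $c\geq r$.
\end{cor}

\begin{cor}
If $c<24$, then $\dim V_N$ is bounded by a function of $c$ and $N$ alone.
\end{cor}

\begin{proof}
Choose $\beta$ so that the right-hand side of \eqref{main} is $1-\delta$ with $\delta>0$. The left-hand side is at least $1-1/\tr_Ve^{-\beta L_0}$. So $\tr_Ve^{-\beta L_0}\leq1/\delta$.
\end{proof}

\section{Lisse unitary vertex algebras}

Let $V$ be unitary and lisse. Then it is strongly finitely generated, $A(V)$ is finite dimensional, and there are finitely many simple modules $X$. Their trace functions $Z_X$ are linearly independent. We need three further known results.

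\begin{itemize}
\item[(A)] \cite{Zh,DLM2,Miy} The eigenvalues of $[\omega]$ on $A(V)$ are rational. The functions $Z_X$ and $SZ_X$ lie in the space of genus one conformal blocks. A nonzero block $\Phi$ satisfies, as $\tau\to i\infty$,
$$\Phi(v,\tau)=q^{\mu-c/24}\Big(\psi\big([v]\,e^{2\pi i\tau([\omega]-\mu)}\big)+O(|q|^\delta)\Big)$$
for some $\delta>0$. Here $\mu$ is an eigenvalue of $[\omega]$, called the leading exponent. The functional $\psi$ on $A(V)$ is nonzero and symmetric, and it is supported on the summand of $A(V)$ on which $[\omega]-\mu$ is nilpotent.
\item[(B)] \cite{DLM1} The higher Zhu algebra $A_n(V)$ is a quotient of $V$ and maps onto $A(V)$. The nonzero levels $X(0),\dots,X(n)$ of a simple module are simple $A_n(V)$-modules under $v\mapsto v_0$. Among them only the top level $X(0)$ factors through $A(V)$.
\item[(C)] \cite{Mc} Suppose that $SZ_V=\sum_Xs_XZ_X$ with $s_X\in\CC$. Then the finite length $V$-modules form a rigid, hence finite, tensor category. For each module $X'$ there is a natural endomorphism $\eta_{X'}$ of the identity functor, given by an open Hopf link, such that $SZ_{X'}=\sum_Xs_X\,\eta_{X',X}\,Z_X$. Here $\eta_{X',X}$ is the scalar by which it acts on $X$.
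\end{itemize}

\begin{thm}\label{rational}
Every unitary lisse vertex operator algebra is rational.
\end{thm}

\begin{proof}
We first show that $SZ_V$ is a linear combination of the $Z_X$. Suppose not. Write $SZ_V=\sum s_XZ_X+\Phi$, with the $s_X$ chosen so that the leading exponent $\mu$ of $\Phi$ is as large as possible. Let $\psi$ be as in (A), and let $\mathcal R$ be the radical of $A(V)$.

If $\psi(\mathcal R)=0$, then $\psi$ is a combination of traces on top levels of simple modules of lowest weight $\mu$. Subtracting the corresponding $Z_X$ would raise the leading exponent. So there is a largest $j\geq1$ with $\psi(\mathcal R^j)\neq0$. Pick $r\in\mathcal R^j$ with $\psi(r)\neq0$. Let $p$ be the central idempotent of the summand in (A). It is a real polynomial in $[\omega]$, so $p^\dagger=p$.

By (B) and the Chinese remainder theorem, there are $u,v\in V$ with $[u]=r$ and $[v]=p$ whose zero modes vanish on all non-top levels of weight at most $\mu$ of all simple modules. Then on every simple module $u_0$ vanishes in weights $\leq\mu$, and $v_0$ vanishes in weights $<\mu$.

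For $\tau\in i\RR_{>0}$ the sesquilinear form
$$B_\tau(a,b)=q^{c/24-\mu}\,SZ_V(a\circ_\tau b^\dagger,\tau)$$
is positive semidefinite by Proposition \ref{positive}. We estimate it as $\tau\to i\infty$, using \eqref{zhu0} for the $Z_X$ and (A) for $\Phi$. The elements $rr^\dagger$ and $rp([\omega]-\mu)$ lie in the ideal $\mathcal R^{j+1}$, on which $\psi$ vanishes. So for some $\delta,K>0$,
$$B_\tau(u,u)=O(|q|^\delta),\qquad B_\tau(v,v)=O(|\tau|^K),\qquad B_\tau(u,v)\to\psi(r)\neq0 .$$
This contradicts the Cauchy--Schwarz inequality.

Thus (C) applies. The $SZ_{X'}$ with $X'$ simple are linearly independent, so the square matrix $(s_X\eta_{X',X})$ is invertible. In particular, the natural endomorphisms $\eta_{X'}$ separate the simple modules. Therefore $\operatorname{Ext}^1(V,X)=0$ for simple $X\not\cong V$. In a finite tensor category over $\CC$ the unit object has no self-extensions \cite[Theorem 4.4.1]{EGNO}. Hence $V$ is projective, and the category is semisimple \cite[Corollary 4.2.13]{EGNO}. For a lisse algebra this is rationality.
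\end{proof}

\begin{rem}
The passage from modular invariance to rationality is also studied in \cite{WY}. By Theorem \ref{rational}, the strong rationality hypothesis of \cite{OAI} can be weakened to $C_2$-cofiniteness.
\end{rem}

\section{Unitary principal $W$-algebras}

Let $\g$ be a simple Lie algebra of rank $n$, with long roots of square length $2$. Let $h$, $h^\vee$ and $r^\vee$ be its Coxeter, dual Coxeter and lacing numbers, and let ${}^Lh^\vee$ be the dual Coxeter number of the Langlands dual ${}^L\g$. Put $\kappa=k+h^\vee\neq0$. The universal algebra $\W^k(\g)$ is freely generated by $n$ fields and has central charge
\begin{equation}\label{cc}
c=n-\frac{12}\kappa(\rho-\kappa\rho^\vee,\rho-\kappa\rho^\vee)=-\frac n\kappa\big((h+1)\kappa-h^\vee\big)\big(r^\vee\,{}^Lh^\vee\kappa-h-1\big).
\end{equation}
Its simple quotient $\W_k(\g)$ is $\CC$ exactly when $c=0$. Feigin--Frenkel duality identifies the algebras attached to $(\g,\kappa)$ and $({}^L\g,1/r^\vee\kappa)$. For $n\geq2$ set
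$$\mathcal U_n=\Big\{\frac m{m+1}: n\leq m\leq2n+1\Big\}\cup\Big\{\frac{2n-1}{2n+1},\ \frac{2n+1}{2n+3}\Big\}.$$

\begin{thm}\label{class}
Let $\kappa\in\CC^\times$. If $\g$ is not simply laced, assume that $\kappa$ is real. Then $\W_k(\g)$ is unitary exactly in the following cases.
\begin{itemize}
\item[(a)] Types $A,D,E$: $c\in[n,\infty)$, or $c=n\big(1-\frac{h(h+1)}{m(m+1)}\big)$ for an integer $m\geq h$.
\item[(b)] Type $B_n$, $n\geq3$: $\kappa<0$ or $\kappa\in\mathcal U_n$.
\item[(c)] Type $C_n$, $n\geq3$: $\kappa<0$ or $\frac1{2\kappa}\in\mathcal U_n$.
\item[(d)] Type $B_2=C_2$: $\kappa<0$, $\kappa\in\mathcal U_2$ or $\frac1{2\kappa}\in\mathcal U_2$.
\item[(e)] Types $F_4,G_2$: $\kappa<0$ or $c=0$.
\end{itemize}
\end{thm}

By duality we may leave out type $C_n$ for $n\geq3$. In the simply laced case $c=n\big(1-h(h+1)(\kappa+\kappa^{-1}-2)\big)$. So there $c\geq n$ means that $\kappa<0$ or $|\kappa|=1$, and every other real $c$ has $\kappa>0$.

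\subsection{Necessity}
Suppose that $\W_k(\g)$ is unitary and $\kappa>0$. If $\kappa$ is irrational, then $\W^k(\g)$ is simple \cite{Ar,AF}. So $\ceff=n>c$, against Theorem \ref{cardy}. Hence $\kappa=p/p'$ in lowest terms. Since $c\geq0$, formula \eqref{cc} gives
\begin{equation}\label{window}
\frac{h^\vee}{h+1}\leq\frac p{p'}\leq\frac{h+1}{r^\vee\,{}^Lh^\vee}.
\end{equation}
The level is non-degenerate admissible in the following two cases:
\begin{align*}
&(p',r^\vee)=1,\quad p\geq h^\vee,\quad p'\geq h, &&\text{where we put }\varrho=\rho;\\
&r^\vee\mid p',\quad p\geq h,\quad p'\geq r^\vee\,{}^Lh^\vee, &&\text{where we put }\varrho=\rho^\vee .
\end{align*}
At such levels $\ceff=n-12|\varrho|^2/pp'$ \cite{FKW,AEM}, and Theorem \ref{cardy} becomes
\begin{equation}\label{norm}
|p'\rho-p\rho^\vee|^2\leq|\varrho|^2 .
\end{equation}

\emph{Types $A,D,E$.} The value $\kappa=1$ gives $c=n$. Otherwise we may assume by duality that $j=p'-p>0$. By \eqref{window} we have $p\geq jh$, so the level is non-degenerate admissible. Then \eqref{norm} forces $j=1$, which is the discrete series with $m=p$.

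\emph{Type $B_n$.} Here $(h,h^\vee,{}^Lh^\vee)=(2n,2n-1,n+1)$. With $j=p'-p$, condition \eqref{window} reads $j(n-\frac12)\leq p\leq j(2n+1)$. For $j=1$ this gives the first part of $\mathcal U_n$. If $j=2$, then $p'$ is odd and $p\geq2n-1$. If $j\geq3$, then $p\geq2n$. So for $j\geq2$ the level is non-degenerate admissible. From $\rho^\vee=(n,\dots,1)$ and $\rho=(n-\frac12,\dots,\frac12)$ we find that \eqref{norm} is
$$j^2(n^2-1)+3(jn-p)^2\leq\begin{cases}4n^2-1,&p'\text{ odd},\\ 2(n+1)(2n+1),&p'\text{ even}.\end{cases}$$
For $j=2$ this gives $p=2n\pm1$. For $j\geq3$ it gives $n=2$ and $\kappa\in\{\frac58,\frac7{10}\}$. These two values are dual to $\frac45,\frac57\in\mathcal U_2$.

\emph{Type $G_2$.} By duality assume $3\nmid p'$. Condition \eqref{window} is $\frac47\leq\kappa\leq\frac7{12}$, which forces $p'\geq7$ and $p\geq4$. We have $|\rho|^2=\frac{14}3$, $(\rho,\rho^\vee)=8$ and $|\rho^\vee|^2=14$. So \eqref{norm} is $(7p'-12p)^2+3p^2\leq49$. Hence $\kappa=\frac47$ and $c=0$.

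\emph{Type $F_4$.} By duality assume that $p'$ is odd. Condition \eqref{window} is $\frac9{13}\leq\kappa\leq\frac{13}{18}$. If $p'<13$, then $\kappa=\frac57$ and $c=\frac8{35}$. This is excluded by the case $\g=\mathfrak{sl}_2$, applied to the Virasoro subalgebra. Otherwise $p'\geq13$ and $p\geq9$. We have $|\rho|^2=39$, $(\rho,\rho^\vee)=55$ and $|\rho^\vee|^2=78$. So \eqref{norm} is $(39p'-55p)^2+17p^2\leq39^2$. Hence $\kappa=\frac9{13}$ and $c=0$.

\subsection{The continuous series}
The following lemma is an algebraic version of a device used for the Virasoro and $W_3$-algebras in \cite{BS,CTW2}. The conformal vectors of the two algebras are allowed to differ.

\begin{lem}\label{inherit}
Let $(V,\Theta)$ be unitary, and let $W\subset V$ be a $\Theta$-stable graded vertex subalgebra with $W_1=0$. If $W$ has a $\Theta$-fixed conformal vector that induces its grading, then $W$ is unitary.
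\end{lem}

\begin{proof}
Let $B(u,v)$ be the coefficient of $\vac$ in $Y((-1)^{L_0}\Theta u,1)v$. This does not involve the conformal vector. In each of $V$ and $W$, with its own $L_1$ and its own invariant form, invariance gives
$$B(u,v)=\big(e^{L_{-1}}e^{L_1}\Theta u,v\big)=\big(\Theta e^{L_1}u,e^{L_1}v\big).$$
Since $e^{L_1}$ is invertible, $B$ is positive definite on $V$, and therefore $(\Theta\,\cdot,\cdot)$ is positive definite on $W$.
\end{proof}

Let $\mathsf H$ be the Heisenberg vertex algebra with generators $b_x$, $x\in\mathfrak h$, and $b_x(z)b_y(w)\sim(x,y)(z-w)^{-2}$. It is unitary, with $\Theta b_x=-b_{\bar x}$. For $\epsilon^2=\kappa$, the Miura map identifies $\W^k(\g)$ with a graded subalgebra $W_\epsilon\subset\mathsf H$. Its conformal vector is $\omega_{\mathsf H}+\partial b_{\epsilon\rho^\vee-\rho/\epsilon}$. The graded pieces of $W_\epsilon$ vary continuously with $\epsilon\in\CC^\times$. For generic $\epsilon$, the algebra $W_\epsilon$ is the joint kernel of the screening operators with momenta $-\alpha_i/\epsilon$, and also of those with momenta $\epsilon\alpha_i^\vee$ \cite[Chapter 15]{FB}, \cite{ACL}.

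By continuity $\Theta W_\epsilon=W_{-\bar\epsilon}$ for all $\epsilon$, and $W_\epsilon=W_{-1/\epsilon}$ if $\g$ is simply laced. So Lemma \ref{inherit} applies if $\kappa<0$, and also if $\g$ is simply laced and $|\kappa|=1$. In these cases $\W^k(\g)$ is unitary, hence simple and equal to $\W_k(\g)$.

\subsection{The discrete series}
In types $A,D,E$ the algebras in question are the unitary cosets $\operatorname{Com}(L_{\ell+1}(\g),L_\ell(\g)\otimes L_1(\g))$ with $\ell=m-h$ \cite{ACL}. It remains to treat $\g=\mathfrak{so}_{2n+1}$ and $\kappa\in\mathcal U_n$. At $\kappa=\frac m{m+1}$ we have
$$c=\frac{n(2n+1-m)(2m+1-2n)}{m(m+1)}.$$
For $m=2n+1$ and for $\kappa=\frac{2n-1}{2n+1}$ we have $c=0$.

For $m=2n$ the level is non-degenerate admissible and $c=\ceff=\frac12$. Since $\ceff<1$, the Virasoro subalgebra is $\mathcal L_{1/2}$. Its only simple module with integral weights is itself, so $\W_k(\g)=\mathcal L_{1/2}$.

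For $m=n$ and $m=2n-1$ we have $c=1$. Omit one screening operator, so as to leave a diagram of type $A_{n-1}$ or $B_{n-1}$ respectively. By continuity $W_\epsilon\subset W'\otimes\mathsf H_1$, where $W'$ is the $W$-algebra of that diagram and $\mathsf H_1$ is a Heisenberg algebra of rank one. By \eqref{cc}, $W'$ has central charge $0$, so it maps onto $\CC$. We obtain a homomorphism $\W^k(\g)\to\mathsf H_1$. Since $c=1$, it sends $\omega$ to the standard conformal vector. As a Virasoro module $\mathsf H_1=\bigoplus_{j\geq0}L(1,j^2)$ is multiplicity free, so the image is $\Theta$-stable. The image is therefore unitary, hence simple and isomorphic to $\W_k(\g)$.

In the remaining cases $c>1$, and we quote coincidences among quotients of the even spin algebra $\W^{\mathrm{ev}}(c,\lambda)$, due to Kanade and Linshaw \cite{KL} and to Creutzig and Linshaw \cite{CL}. Let $\mathcal F(N)$ denote $N$ free fermions, and let $N_\ell(\mathfrak{sl}_2)$ be the parafermion algebra. Let $\mathcal C(N,\ell)$ and $\mathcal N(\ell)$ be the subalgebras generated in weights at most $4$ of
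$$\operatorname{Com}\big(L_{\ell+1}(\mathfrak{so}_N),L_\ell(\mathfrak{so}_N)\otimes\mathcal F(N)\big)^{\ZZ_2}\qquad\text{and}\qquad N_\ell(\mathfrak{sl}_2)^{\ZZ_2},$$
respectively. Then
\begin{equation}\label{coincide}
\W_k(\mathfrak{so}_{2n+1})\cong\begin{cases}\mathcal C(2n+1-m,\,2m+1-2n),&\kappa=\frac m{m+1},\ n<m<2n-1,\\[2pt] \mathcal N(2n+1),&\kappa=\frac{2n+1}{2n+3}.\end{cases}
\end{equation}
The levels on the right are positive integers. Unitarity passes to these cosets and orbifolds, and to $\Theta$-stable subalgebras containing the conformal vector. This completes the proof of Theorem \ref{class}. \qed

\begin{rem}
The coincidences \eqref{coincide} are easy to check in the symmetric coordinates of \cite{Pr}. Write a parameter of $\W^{\mathrm{ev}}$ as $(x_1,x_2,x_3;\sigma)$, up to scaling, with $\sum x_i=0$ and $c=\frac12\prod(1+\sigma/x_i)$. The truncation curves are
\begin{align*}
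\W^k(\mathfrak{so}_{2n+1})&:\quad(1,\,-\kappa,\,\kappa-1;\ (2n+1)\kappa-2n),\\
\mathcal C(N,\ell)&:\quad(N+\ell-1,\,2-N-\ell,\,-1;\ 1-N),\\
\mathcal N(\ell)&:\quad(\ell+2,\,-\ell,\,-2;\ 2-\ell).
\end{align*}
The case $N=4$ is $m=2n-3$, that is, $\kappa=\frac{n-1}{2n-3}$ for $\mathfrak{sp}_{2n}$. This is the unitary series of permutation orbifolds $(\mathcal L_c^{\otimes2})^{S_2}$ found in \cite{MPS}.
\end{rem}

\section{Future work}

Strong finite generation was used only to prove Proposition \ref{energy} and to ensure that $e^{-\beta L_0}$ is of trace class. We do not know whether these two properties hold for every unitary vertex operator algebra. The first would give the conjecture of \cite{CKLW} in full, and the two together would give \eqref{main} in general.

Theorem \ref{class} does not treat non-real levels outside the simply laced types. Since $c$ must be real, only the circle $|\kappa|=|\rho|/|\rho^\vee|$ is in question. We expect that it contains no further unitary algebras.

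Finally, the theorem of \cite{FQS} also lists the unitary highest weight modules. Proposition \ref{positive} suggests that $SZ_V$ is always an integral of trace functions of unitary modules. It would be interesting to prove this, and to decide which unitary modules occur.

\end{document}
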